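\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[centering,top=3cm,bottom=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathbb B}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\renewcommand{\d}{\mathrm d}
\newcommand{\ext}{{\wedge}}
\newcommand{\emp}{\mathbf e}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\vol}{vol}
\setlist[enumerate]{label=(\arabic*)}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A (Main Theorem)}
\newtheorem*{corA}{Corollary A1}
\newtheorem*{thmB}{Theorem B}
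\newtheorem*{corB}{Corollary B1}
\newtheorem*{hypone}{Hypothesis H1}
\newtheorem*{hyptwo}{Hypothesis H2}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}

\title[Conditioned stochastic stability for smooth maps]{Conditioned stochastic stability of equilibrium states for arbitrary smooth maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove conditioned stochastic stability of equilibrium states without any hyperbolicity assumption. Let $T$ be a $\mathcal C^\infty$ map of a closed manifold, possibly with a hole, and let $\psi$ be a continuous potential. We condition small random perturbations of $T$ upon survival, and weight each trajectory by $e^{S_n\psi}$ times the largest volume expansion along it. On hyperbolic sets this reduces to the weight used in earlier work. We show that, as the noise vanishes, the exponential growth rate of the process converges to the topological pressure and its quasi-ergodic measures accumulate only on equilibrium states. If the volume expansion is raised to a power $s\ge0$, the corresponding statement holds for all smooth maps if and only if $s\geq1$. The main new tool is an anti-concentration inequality for products of random matrices, which takes the place of Pesin theory.
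\end{abstract}

\keywords{Stochastic stability; quasi-ergodic measures; thermodynamic formalism; Lyapunov exponents; Yomdin theory}
\subjclass[2020]{37D35; 37H15; 37H30; 37C40; 60J05}

\maketitle
\tableofcontents

\section{Introduction}

A chaotic system has a very large set of invariant measures. The thermodynamic formalism singles out some of them, the equilibrium states, by a variational principle. It is natural to ask whether these measures can also be recovered from the behaviour of the system under small noise. Stationary measures of random perturbations are not enough for this purpose, since they describe only typical trajectories and ignore transients.

Bassols Cornudella, Castro and Lamb~\cite{BCL} proposed to weight the random trajectories and to condition them upon staying in a given region. Stationary measures are then replaced by \emph{quasi-ergodic measures}, and a zero-noise limit of these is called \emph{conditioned stochastically stable}. They proved that equilibrium states of H\"older potentials on uniformly expanding repellers are stable in this sense. Bassols Cornudella and Castro~\cite{BC} extended the result to uniformly hyperbolic sets. Both proofs depend on spectral properties of transfer operators that come from uniform hyperbolicity. Such properties are not available for most systems of interest, including H\'enon maps and the standard map at general parameters.

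In this paper we show that the phenomenon does not depend on hyperbolicity. Once the weight is written in a form that makes sense for every map, it holds for all $\mathcal C^\infty$ maps, in every dimension, and for all continuous potentials.

\subsection{Conditioned stochastic stability without hyperbolicity}

Let $T:M\to M$ be a smooth map, let $\partial\subset M$ be an open hole, possibly empty, and set
\[
K=M\setminus\partial,\qquad \Lambda=\bigcap_{n\ge0}T^{-n}(K).
\]
Let $X_n=T^n_\w(X_0)$ be a random perturbation of $T$ of size $\e$, with $X_0$ uniformly distributed on $K$. Let $\tau$ be the first time it enters $\partial$, and write $S_n\psi=\sum_{j<n}\psi(X_j)$.

To obtain the equilibrium state of $\psi$, the papers~\cite{BCL,BC} give a trajectory the weight $e^{S_n\phi}$ with $\phi=\psi+\log|\det \d T|_{E^u}|$. The unstable Jacobian compensates for the small probability of following an unstable orbit. A general map has no continuous unstable bundle $E^u$. Moreover, the sum $\chi(\mu)$ of the positive Lyapunov exponents need not be the integral of any continuous function. For $x\mapsto4x(1-x)$, for instance, periodic measures with $\chi=\log2$ accumulate on $\delta_0$, for which $\chi=\log 4$.

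We therefore measure the unstable Jacobian along the random trajectory itself. Let
\[
J_n=\|\ext\,\d T^n_\w(X_0)\|=\max_{E}\big|\det \d T_\w^n(X_0)|_E\big|,
\]
where $E$ ranges over the subspaces of $T_{X_0}M$ of all dimensions, the zero subspace contributing $1$. Put $W_n=e^{S_n\psi}J_n\1_{\{\tau>n\}}$. The \emph{growth rate} of the weighted process is $\lambda_\e=\lim_n\E[W_n]^{1/n}$. Its \emph{quasi-ergodic measures} are the accumulation points, as $n\to\infty$, of the conditioned Birkhoff averages
\begin{equation}\label{eq:qem}
\frac{1}{\E[W_n]}\,\E\Big[W_n\,\frac1n\sum_{j=0}^{n-1}\delta_{X_j}\Big].
\end{equation}
This is again a weighted Markov process, provided that the particle carries a tangent plane with it (Remark~\ref{rmk:markov}). Our main result is the following (see Theorem~\ref{thm:global} for a more general statement).

\begin{thmA}
Let $T$ be a $\mathcal C^\infty$ map of a closed manifold, perturbed as in Section~\ref{sec:noise}. Assume that $\Lambda\ne\emptyset$ and that every invariant measure on $\Lambda$ has its support in $\Int K$. Then, for every continuous potential $\psi$:
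\begin{enumerate}
\item $\log\lambda_\e$ converges to the topological pressure $P(T,\psi,\Lambda)$ as $\e\to0$, and
\item if $\nu_\e$ is any quasi-ergodic measure at noise level $\e$, then every weak$^*$ accumulation point of $\nu_\e$ as $\e\to0$ is an equilibrium state of $\psi$ on $\Lambda$.
\end{enumerate}
In particular, if the equilibrium state $\nu$ is unique, then $\nu_\e\to\nu$.
\end{thmA}

In the last case we call $\nu$ conditioned stochastically stable. The map may have critical points, homoclinic tangencies and zero Lyapunov exponents, and it need not be transitive. The condition on supports is automatic when there is no hole. Combining Theorem~A with known uniqueness results gives the following.

\begin{corA}
Let $T$ be a $\mathcal C^\infty$ map of a closed manifold and let $\partial=\emptyset$.
\begin{enumerate}
\item Every ergodic measure of $T$ is conditioned stochastically stable for some continuous potential.
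\item If $T$ is a transitive surface diffeomorphism with positive entropy, then its measure of maximal entropy is conditioned stochastically stable for $\psi=0$.
\end{enumerate}
\end{corA}

\subsection{Lyapunov weights and natural measures}

More generally, we may replace $J_n$ by $J_n^s$ in the weight, with $s\ge0$. For $s=0$ this is the process of~\cite{BCL}, and for $s=0$ and $\psi=0$ its zero-noise limits model the natural measures of Kantz and Grassberger~\cite{KG}. For $s>0$ it is a version of the \emph{Lyapunov weighted dynamics} of Tailleur and Kurchan~\cite{TK}. That algorithm adds noise to a deterministic system, and its use presupposes that the zero-noise limit is not singular~\cite[Section~2]{LLKT}. The expected limit of $\log\lambda_\e$ is
\begin{equation}\label{eq:Ps}
P_s=\sup_{\mu}\Big(h(\mu)+\int\psi\,\d\mu+(s-1)\chi(\mu)\Big),
\end{equation}
where $\mu$ ranges over the invariant measures on $\Lambda$ and $h$ is the metric entropy. We determine the values of $s$ for which this is always correct.

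\begin{thmB}
In the setting of Theorem~A, use the weight $e^{S_n\psi}J_n^s\1_{\{\tau>n\}}$.
\begin{enumerate}
\item If $s\ge1$, then $\log\lambda_\e\to P_s$, and every zero-noise accumulation point of quasi-ergodic measures attains the supremum in~\eqref{eq:Ps}.
\item If $0\le s<1$, then $\liminf_{\e\to0}\log\lambda_\e\ge P_s$. There is a surface diffeomorphism for which, with $\psi=0$, this inequality is strict for every such $s$.
\end{enumerate}
\end{thmB}

Thus no general theorem is possible for $s=0$. Theorem~\ref{thm:global} shows that the only obstruction is a drop of the Lyapunov exponents of the conditioned process. A dominated splitting can exclude such a drop, and then the weights of~\cite{BCL,BC}, which depend only on the position, suffice.

\begin{corB}
In the setting of Theorem~A, let $T$ be a diffeomorphism with a dominated splitting $E^{cs}\oplus E^{cu}$ over $\bigcap_{n\in\mathbb Z}T^n(K)$, and let $u$ be a continuous extension of $\log|\det\d T|_{E^{cu}}|$ to $M$. Assume that $\psi$ has a unique equilibrium state $\nu$ on $\Lambda$, whose exponents are non-negative along $E^{cu}$ and non-positive along $E^{cs}$. Then, for the weight $e^{S_n(\psi+u)}\1_{\{\tau>n\}}$, we have $\log\lambda_\e\to P(T,\psi,\Lambda)$ and $\nu_\e\to\nu$.
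\end{corB}

The choice $\psi=-u$ gives the unweighted process and the natural measure. For a partially hyperbolic set whose centre has a dominated splitting into line bundles, the sign condition can always be met by choosing $E^{cu}$ according to the exponents of $\nu$.

\subsection{Context of the results}

The closest earlier results are~\cite{BCL,BC} and the work of Kifer~\cite{Kif} on principal eigenvalues of small diffusions around hyperbolic flows. All three assume uniform hyperbolicity. In two respects~\cite{BCL,BC} give more than we do. They need only finite smoothness, and they prove uniqueness of the quasi-ergodic measure at fixed $\e$. We do not claim uniqueness at fixed $\e$, and prove our statements for every accumulation point of~\eqref{eq:qem} (see also Remark~\ref{rmk:limit}).

Without noise, the growth rate of $\int\|\ext\,\d T^n\|$ is at least the topological entropy by Przytycki~\cite{Prz} and Newhouse~\cite{New88}. Kozlovski~\cite{Koz} proved equality for $\mathcal C^\infty$ maps and showed that it fails in finite smoothness. Item (1) of Theorem~A says that this formula, with a potential and a hole, is stable under noise.

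Our upper bound follows known lines. It uses Yomdin's theory~\cite{Yom,Gro} in the way of~\cite{Koz}, localised near one invariant measure as in Burguet~\cite{Bur20}. Yomdin's theory was applied to random maps by Kifer and Yomdin~\cite{KY}, and to zero-noise limits by Klapper and Young~\cite{KlY} and by Cowieson and Young~\cite{CY}.

The main difficulty is the lower bound. Since $n\to\infty$ is taken before $\e\to0$, it does not follow from the deterministic formula. It cannot be obtained from persistent horseshoes either, since a smooth map of positive entropy may have no periodic orbit~\cite{Her}. As in the deterministic escape rate bound of Demers, Wright and Young~\cite{DWY}, we count typical orbits by the Brin--Katok formula and estimate the cost of following each of them. Two new estimates are needed.

First, we show that the process follows a typical orbit of an ergodic measure $\mu$, at distance $O(\e)$, with probability at least about $e^{-n\chi(\mu)}$. This uses the symmetry of the noise, and it is false for biased noise.

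Second, we show that the derivative along the random trajectory still grows like $e^{n\chi(\mu)}$, at a negligible further cost. The stability theorems for Lyapunov exponents of Ledrappier and Young~\cite{LY} and of Froyland, Gonz\'alez-Tokman and Quas~\cite{FGQ} require non-degenerate noise on the matrices. Here the noise may be additive, so that it acts on the derivative only through the position, and the derivative may be singular. We use instead an anti-concentration inequality for matrix products whose exponent does not depend on the number of factors.

\subsection{Outline}

Section~\ref{sec:setup} contains the hypotheses, the precise results and examples. Section~\ref{sec:cons} collects elementary facts and introduces coordinates along an orbit. In Section~\ref{sec:local} we solve the local problem, which is to estimate the weight of the trajectories whose statistics are close to one invariant measure. In Section~\ref{sec:global} we combine these estimates and prove the results stated above. Appendix~\ref{sec:app} proves the inequality for matrix products and is independent of the rest of the paper.

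\section{Setup, main results and examples}\label{sec:setup}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d$, with volume $\rho$.

\begin{notation}
We use the following conventions.
\begin{enumerate}[label=(\roman*)]
\item $\mathcal M_1(K)$ is the space of Borel probability measures on $K$. We metrise its weak$^*$ topology by the Kantorovich distance $\sup\{\int g\,\d(\mu-\nu);\ \mathrm{Lip}(g)\le1\}$.
\item $\B$ is the closed unit ball of $\R^d$.
\item For a linear map, $\|\cdot\|$ is the operator norm and $|\cdot|$ is the Hilbert--Schmidt norm. Both are submultiplicative.
\item If $A$ is a linear map between $d$-dimensional Euclidean spaces, $\ext A$ is the induced map on the full exterior algebra, including degree zero. In terms of the singular values $s_i$ of $A$,
\[
\|\ext A\|=\prod_i\max\{1,s_i\},\qquad |\ext A|^2=\prod_i(1+s_i^2)=\det(I+A^*A)=\det(I+AA^*).
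\]
In particular $1\le\|\ext A\|\le|\ext A|\le2^{d/2}\|\ext A\|$.
\end{enumerate}
\end{notation}

\subsection{The deterministic dynamics}

Let $K=M\setminus\partial$ be compact. Let $\mathcal I$ be the set of $T$-invariant probability measures carried by $K$, or equivalently by $\Lambda$.

\begin{hypone}
The map $T:M\to M$ is $\mathcal C^\infty$, the set $\Lambda$ is non-empty, and $\supp\mu\subset\Int K$ for every $\mu\in\mathcal I$.
\end{hypone}

The conditions on $K$ hold if $K=M$, or if $K$ is an isolating neighbourhood of a non-empty invariant set. For $q\geq1$ and $\mu\in\mathcal I$ put
\[
\varphi_q=\frac1q\log\|\ext\,\d T^q\|,\qquad \chi(\mu)=\lim_{q\to\infty}\int\varphi_q\,\d\mu=\inf_{q}\int\varphi_q\,\d\mu .
\]
The functions $\varphi_q$ are continuous and non-negative, and $\chi(\mu)$ is the integrated sum of the positive Lyapunov exponents. The function $\chi$ is affine and upper semicontinuous. So is the entropy $h$, because $T$ is $\mathcal C^\infty$~\cite{New89,Buz}. Both are averages of their values on ergodic components, so the supremum in~\eqref{eq:Ps} may be taken over ergodic measures. By the variational principle $P_1=P(T,\psi,\Lambda)$, and the measures attaining $P_1$ are the equilibrium states.

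\subsection{The random perturbations}\label{sec:noise}

We use a smooth version of the noise model of~\cite{BCL}.

\begin{hyptwo}
The map $F:[-1,1]^m\times M\to M$ is $\mathcal C^\infty$, $F(0,\cdot)=T$, and $\partial_\w F(0,x)$ is surjective for every $x\in M$. The parameters $\w_0,\w_1,\dots$ are independent and uniformly distributed on $[-\e,\e]^m$.
\end{hyptwo}

Additive noise on a torus is an example. Write $T_{\w_j}=F(\w_j,\cdot)$, $T^n_\w=T_{\w_{n-1}}\circ\dots\circ T_{\w_0}$ and $X_n=T_\w^n(X_0)$. Let $\tau=\inf\{n\ge0;\ X_n\in\partial\}$, and set
\[
J_n=\|\ext\,\d T^n_\w(X_0)\|,\qquad \chi_n=\frac1n\log J_n,\qquad \emp_n=\frac1n\sum_{j=0}^{n-1}\delta_{X_j}.
\]
Then $0\le\chi_n\le\Theta$, where $\Theta=\max\log\|\ext\,\partial_xF\|$. We write $\P_\eta$ and $\E_\eta$ when $X_0$ has law $\eta$, and $\P_x$ and $\E_x$ when $X_0=x$. The dependence on $\e$ is left implicit.

Fix $\psi\in\mathcal C^0(M)$, $s\ge0$ and $\eta\in\mathcal M_1(K)$. The total weight and the conditioned law at time $n$ are
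\[
Z_n=\E_\eta\big[e^{S_n\psi}J_n^s\1_{\{\tau>n\}}\big],\qquad \d\Q_n=Z_n^{-1}e^{S_n\psi}J_n^s\1_{\{\tau>n\}}\,\d\P_\eta .
\]

\begin{definition}
A \emph{quasi-ergodic measure} is an accumulation point of $\int\emp_n\,\d\Q_n$ as $n\to\infty$. Unless stated otherwise, $\eta$ is the normalised volume on $K$.
\end{definition}

\subsection{Main results}

The first theorem is local in the space of measures.

\begin{theorem}\label{thm:local}
Assume Hypotheses H1 and H2. Let $\mu\in\mathcal I$ and $\gamma>0$.
\begin{enumerate}
\item There is a neighbourhood $\mathcal U$ of $\mu$ in $\mathcal M_1(M)$ such that, for all small $\e>0$,
\[
\limsup_{n\to\infty}\frac1n\log\sup_{x\in M}\E_x\big[J_n\1_{\{\emp_n\in\mathcal U\}}\big]\le h(\mu)+\gamma .
\]
\item Suppose that $\mu$ is ergodic and let $\mathcal U$ be any neighbourhood of $\mu$. There is $\e_0>0$ such that, for $0<\e\le\e_0$ and every open ball $B$ centred at a point of $\supp\mu$,
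\[
\liminf_{n\to\infty}\frac1n\log\int_B\P_x\big[\tau>n,\ \emp_n\in\mathcal U,\ |\chi_n-\chi(\mu)|<\gamma\big]\,\rho(\d x)\ge h(\mu)-\chi(\mu)-\gamma .
\]
\end{enumerate}
\end{theorem}

The global theorem describes the pair $(\emp_n,\chi_n)$. On $\{\tau>n\}$ this pair lies in the compact convex space $\mathcal X=\mathcal M_1(K)\times[0,\Theta]$, which we equip with the sum of the two distances. Define
\[
\mathcal D=\{(\mu,\sigma);\ \mu\in\mathcal I,\ 0\le\sigma\le\chi(\mu)\},\qquad
G_s(\mu,\sigma)=h(\mu)+\int\psi\,\d\mu+(s-1)\sigma\quad\text{on }\mathcal D .
\]
Put $G_s=-\infty$ on $\mathcal X\setminus\mathcal D$, and let $\mathcal D_s=\{G_s\ge P_s\}$.

\begin{theorem}\label{thm:global}
Assume Hypotheses H1 and H2, and let $\psi\in\mathcal C^0(M)$ and $s\ge0$. Let $\eta$ be either the normalised volume on $K$, or $\delta_x$, where $\d T(x)$ is invertible and $x$ lies in the support of an ergodic measure attaining $P_s$. Then $\mathcal D_s$ is non-empty, compact and convex, and the following hold.
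\begin{enumerate}
\item $\displaystyle P_s\le\liminf_{\e\to0}\liminf_{n\to\infty}\frac1n\log Z_n\le\limsup_{\e\to0}\limsup_{n\to\infty}\frac1n\log Z_n\le\max G_s$.
\item For every open set $\mathcal O\supset\mathcal D_s$ there are $c,\e_0>0$ such that, for each $0<\e\le\e_0$ and all sufficiently large $n$,
\[
\Q_n\big[(\emp_n,\chi_n)\notin\mathcal O\big]\le e^{-cn}.
\]
\item If $(\nu_\e,\sigma_\e)$ is any accumulation point of $\int(\emp_n,\chi_n)\,\d\Q_n$ as $n\to\infty$, then its distance to $\mathcal D_s$ tends to $0$ as $\e\to0$.
\item If $s\ge1$, then $\max G_s=P_s$, and $\mu$ attains the supremum in~\eqref{eq:Ps} for every $(\mu,\sigma)\in\mathcal D_s$. If $s>1$, then in addition $\sigma=\chi(\mu)$.
\end{enumerate}
\end{theorem}

For $s<1$, item (3) shows that a zero-noise limit $(\mu,\sigma)$ either has $\sigma<\chi(\mu)$, or has $\mu$ attaining $P_s$. This is the obstruction mentioned in the Introduction.

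\begin{remark}\label{rmk:markov}
The constant $c$ in item (2) does not depend on $\e$. Hence the theorem is unaffected if the weight is multiplied by a random factor lying between $C_\e^{-1}e^{-n\beta_\e}$ and $C_\e e^{n\beta_\e}$, where $\beta_\e\to0$ as $\e\to0$. Near a uniformly expanding repeller, $J_n$ differs from $\exp S_n\log|\det\d T|$ by such a factor, which gives the weight of~\cite{BCL}.

For a general map and $s>0$, choose $k\in\{0,\dots,d\}$ and then a $k$-plane $E_0\subset T_{X_0}M$ uniformly at random, and put $E_{n+1}=\d T_{\w_n}(X_n)E_n$. Give each step of the Markov chain $(X_n,E_n)$ the weight $e^{\psi(X_n)}|\det\d T_{\w_n}|_{E_n}|^s$. The average over $E_0$ of $|\det\d T^n_\w|_{E_0}|^s$ is comparable to $J_n^s$, with constants depending only on $d$ and $s$. Thus Theorem~\ref{thm:global} also applies to this weighted Markov chain.
\end{remark}

\begin{remark}\label{rmk:limit}
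Let $\eta$ be the normalised volume on $K$ and let $\e$ be small. The transition densities are bounded (Lemma~\ref{lem:coord}), so $Z_{n+1+l}\le C_\e Z_nZ_l$. Therefore $\lambda_\e=\lim Z_n^{1/n}$ exists. The functions $\frac1n\log Z_n$ are convex and $1$-Lipschitz in $\psi$, with derivative $\int\emp_n\,\d\Q_n$. These derivatives converge wherever $\psi\mapsto\log\lambda_\e$ is Gateaux differentiable. By Mazur's theorem, the quasi-ergodic measure at a given noise level is therefore unique for a residual set of potentials.
\end{remark}

\subsection{Examples}\label{sec:examples}

\subsubsection{The standard map}
Let $T(x,y)=(2x-y+k\sin 2\pi x,\,x)$ on $\mathbb T^2$, with additive noise and no hole. Here $J_n=\|\d T^n_\w(X_0)\|$. For every $k$, Theorem~A gives
\[
\lim_{\e\to0}\lim_{n\to\infty}\frac1n\log\E\,\|\d T^n_\w(X_0)\|=h_{\mathrm{top}}(T).
\]
For large $k$ the measure of maximal entropy is unique~\cite{Oba}, so it is conditioned stochastically stable, whether or not there are elliptic islands.

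\subsubsection{H\'enon maps}
Let $T(x,y)=(1-ax^2+y,\,bx)$ with $ab\neq0$, on $\R^2$ or $\mathbb C^2$, with additive noise. The points with bounded full orbit form a compact set. Suppose that it is non-empty, and let $K$ be a closed ball containing it in its interior. After a cut-off outside a larger ball, $T$ becomes a smooth map of a large flat torus satisfying Hypothesis H1. Theorem~A then applies at every such parameter, including those with homoclinic tangencies. On $\mathbb C^2$ the measure of maximal entropy is always unique~\cite{BLS}, and hence it is always conditioned stochastically stable.

\subsubsection{The figure-eight attractor}\label{ex:eight}
Let $T$ be the time-one map of a smooth surface flow with an attracting figure eight, made of a hyperbolic saddle $x_*$ and two homoclinic loops. This is the classical counterexample to the deterministic escape rate formula (see~\cite[Section~2.1]{DWY}). Choose a compact neighbourhood $K$ with $T(K)\subset\Int K$ and $\mathcal I=\{\delta_{x_*}\}$, and let $\psi=0$. For small $\e$ no trajectory is absorbed. Since $J_n\ge1$, we get
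\[
\log\lambda_\e\ge0>(s-1)\chi(\delta_{x_*})=P_s\qquad\text{for }0\le s<1 .
\]

\subsubsection{Biased noise}
Theorem~A can fail if the noise is not centred. Let $T$ be a circle map equal to $x+x^2$ near $K=[-b,b]$, with $b=1/100$. Let $\psi=0$, so that $\mathcal I=\{\delta_0\}$ and $P_1=0$. Take additive noise uniform on $[-\e,2\e]$. Survival up to time $n$ forces $\w_0+\dots+\w_{n-1}\le2b$, which has probability at most $C_\e e^{-n/18}$ by Hoeffding's inequality. Since $J_n\le e^{2bn}$ on $\{\tau>n\}$, we get $\log\lambda_\e\le\frac1{50}-\frac1{18}<0$ for all small $\e$.

\section{Some direct consequences of Hypotheses H1 and H2}\label{sec:cons}

From now on both hypotheses are assumed. Let $A_0,\dots,A_{n-1}$ be composable linear maps with $\log\|\ext A_j\|\le\Theta$. Cut their product into blocks of length $q$, and average over the $q$ possible offsets. This gives
\begin{equation}\label{eq:slide}
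\log\|\ext(A_{n-1}\cdots A_0)\|\le\frac1q\sum_{j=0}^{n-q}\log\|\ext(A_{j+q-1}\cdots A_j)\|+2q\Theta .
\end{equation}
By uniform continuity, every random trajectory therefore satisfies
\begin{equation}\label{eq:chi}
\chi_n\le\int\varphi_q\,\d\emp_n+\frac{2q\Theta}{n}+\Delta_q(\e),\qquad\text{where }\Delta_q(\e)\to0\text{ as }\e\to0 .
\end{equation}

\begin{lemma}\label{lem:D}
Let $\mathcal O$ be a neighbourhood of $\mathcal D$ in $\mathcal X$. If $\e$ is small and $n$ is large, then $(\emp_n,\chi_n)\in\mathcal O$ on $\{\tau>n\}$.
\end{lemma}

\begin{proof}
Let $(\mu,\sigma)$ be a limit of such pairs along a sequence with $\e\to0$ and $n\to\infty$. By compactness, it suffices to show that $(\mu,\sigma)\in\mathcal D$. Since $\dist(T(X_j),X_{j+1})=O(\e)$, we have $\int(g\circ T-g)\,\d\emp_n\to0$ for every continuous $g$. So $\mu\in\mathcal I$. By~\eqref{eq:chi}, $\sigma\le\int\varphi_q\,\d\mu$ for every $q$, and hence $\sigma\le\chi(\mu)$.
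\end{proof}

We next introduce coordinates along the orbit $x_j=T^j(x)$ of a point $x\in M$. Identify each $T_{x_j}M$ isometrically with $\R^d$, and put $A_j=\d T(x_j)$ and $R_j=\partial_\w F(0,x_j)$. Let $\Pi_j$ be the orthogonal projection of $\R^m$ onto $\ker R_j\cong\R^{m-d}$. For small $\w\in\R^m$ and $y\in\R^d$, define
\[
f_j(\w,y)=\exp_{x_{j+1}}^{-1}F(\w,\exp_{x_j}y),\qquad \Phi_j(\w,y)=\big(f_j(\w,y),\Pi_j\w\big)\in\R^d\times\R^{m-d}.
\]
While the random trajectory stays near the orbit, we encode it by
\[
y_j=\exp_{x_j}^{-1}X_j,\qquad z_0=(y_0,0),\qquad z_{j+1}=\Phi_j(\w_j,y_j).
\]
Thus $y_j$ is the first component of $z_j$. Let $\kappa_j(y,\cdot)$ be the law of $\Phi_j(\w_j,y)$; these are the transition kernels of the Markov chain $(z_j)$.

\begin{lemma}\label{lem:coord}
There are $r_0,a,c_0\in(0,1)$ and $C_0\ge1$, independent of $x$, $j$ and $\e$, such that the following hold for all small $\e$. Let $\upsilon$ be the uniform probability on $\{z\in\R^m;\ |z|\le a\e\}$.
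\begin{enumerate}
\item If $|y|\le a\e$, then $\kappa_j(y,\cdot)\ge c_0\upsilon$.
\item There are $2^d\times2^d$ matrices $M_j(z,z')$, defined for all $|z|,|z'|\le r_0$, with Hilbert--Schmidt norm and Lipschitz constant at most $C_0$ and with $M_j(0,0)=\ext A_j$. Along any trajectory with $|z_0|,\dots,|z_n|\le r_0$,
\[
J_n\ge C_0^{-1}\big|M_{n-1}(z_{n-1},z_n)\cdots M_0(z_0,z_1)\big| .
\]
\item Under $\P_x$, the law of $X_1$ has a density that is at most a constant $C_\e$ independent of $x$. It is bounded away from zero on the ball of radius $a\e$ about $T(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivative $\partial_\w\Phi_j(0,0)=(R_j,\Pi_j)$ is invertible. By compactness of $M$, its inverse and the derivatives of $\Phi_j$ of order at most two are bounded uniformly in $x$ and $j$. The inverse function theorem with parameters gives uniform constants $r_0,r_1\in(0,1)$ and $C\ge1$ with the following properties. For $|y|,|z'|\le r_0$, the equation $\Phi_j(\w,y)=z'$ has exactly one solution $\w=g_j(y,z')$ with $|\w|\le r_1$. The map $g_j$ is $C$-Lipschitz, $g_j(0,0)=0$, and $C^{-1}\le|\det\partial_{z'}g_j|\le C$.

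For small $\e$, the density of $\kappa_j(y,\cdot)$ on $\{|z'|\le r_0\}$ is therefore
\[
(2\e)^{-m}\,|\det\partial_{z'}g_j(y,z')|\,\1_{[-\e,\e]^m}\big(g_j(y,z')\big).
\]
With $a=1/(2C)$, the indicator equals $1$ when $|y|,|z'|\le a\e$. This proves (1). Taking $j=0$ and $y=0$ and integrating out the second component proves (3).

For (2), let $y$ be the first component of $z$ and set $M_j(z,z')=\ext\big[(\partial_yf_j)(g_j(y,z'),y)\big]$. Along a trajectory we have $g_j(y_j,z_{j+1})=\w_j$. So the product of the $M_j$ is $\ext\,\d T^n_\w(X_0)$ read in the charts at $x_0$ and $x_n$, and these charts have uniformly bounded distortion.
\end{proof}

\section{The local problem}\label{sec:local}

In this section we prove Theorem~\ref{thm:local}. We write
\[
B_\w(x,n,\delta)=\{y\in M;\ \dist(T^j_\w x,T^j_\w y)\le\delta\text{ for }0\le j\le n\},
\]
and $B_0(x,n,\delta)$ for the corresponding dynamical ball of $T$.

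\subsection{The upper bound}

We use the reparametrisation lemma of Yomdin and Gromov in the following form; see~\cite{Yom}, \cite[Section~3]{Gro}, and~\cite{Bur08} for the algebraic lemma behind it.

\begin{theorem}[Yomdin--Gromov]\label{thm:YG}
For every $r\ge1$ there is $Y=Y(r,d)$ with the following property. Let $R\ge1$ and let $g:[0,1]^d\to\R^d$ be $\mathcal C^r$ with $\|\d^rg\|_\infty\le R$. Then $g^{-1}(\B)$ is covered by the images of at most $YR^{d/r}$ maps $\theta:[0,1]^d\to[0,1]^d$ of class $\mathcal C^r$ such that $\|\d\theta\|_\infty\le1$ and $\|\d^k(g\circ\theta)\|_\infty\le1$ for $1\le k\le r$.
\end{theorem}

\begin{lemma}\label{lem:volume}
For every $\gamma>0$ there are $\delta,C>0$ such that, for all sequences $\w$ in $[-1,1]^m$, all $x\in M$ and all $n$,
\[
\int_{B_\w(x,n,\delta)}\|\ext\,\d T^n_\w\|\,\d\rho\le Ce^{\gamma n}.
\]
\end{lemma}

\begin{proof}
Fix $r$ with $d\Theta/r<\gamma$, and let $q$ be an integer to be chosen. Consider the rescaled charts $\xi_i(v)=\exp_{T^{iq}_\w x}(\delta v)$ and the maps
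\[
H_i=\xi_{i+1}^{-1}\circ T_{\w_{(i+1)q-1}}\circ\dots\circ T_{\w_{iq}}\circ\xi_i,\qquad H^i=H_{i-1}\circ\dots\circ H_0 .
\]
The $k$-th derivative of $H_i$ is $O_q(\delta^{k-1})$. Hence, for $\delta=\delta(q,r)$ small, $H_i$ is defined near $(1+\sqrt d)\B$ and satisfies $\|\d^kH_i\|\le2e^{q\Theta}$ there for $1\le k\le r$. Put $V_i=\xi_0^{-1}(B_\w(x,iq,\delta))$, so that $H^i(V_i)\subset\B$.

We claim that $V_i$ is covered by the images of at most $C_dN^i$ maps $\theta:[0,1]^d\to\R^d$, each image meeting $V_i$, such that $H^i\circ\theta$ is defined and
\[
\|\d\theta\|_\infty\le1,\qquad\|\d^k(H^i\circ\theta)\|_\infty\le1\quad(1\le k\le r).
\]
Here $N=Y(C_re^{q\Theta})^{d/r}$, and $C_d,C_r\ge 1$ depend only on $d$ and $r$. For $i=0$, take translates of the unit cube. If $\theta$ is a map of generation $i$, then the image of $H^i\circ\theta$ meets $\B$, and so it lies in $(1+\sqrt d)\B$. Thus $H^{i+1}\circ\theta$ is defined, and its $r$-th derivative is at most $C_re^{q\Theta}$ by the chain rule. Apply Theorem~\ref{thm:YG} to it, compose $\theta$ with the resulting maps, and discard the compositions whose images miss $V_{i+1}$. This proves the claim. Now fix $q$ so large that $N\le e^{\gamma q}$.

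For $d\times d$ matrices $A$ and $S$ with $\|S\|\le1$ and $\|AS\|\le1$,
\[
\|\ext A\|\,|\det S|\le\sqrt{\det(I+A^*A)}\,|\det S|=\sqrt{\det\big(S^*S+(AS)^*AS\big)}\le2^{d/2}.
\]
Apply this with $A=\d H^i$ and $S=\d\theta$. The area formula gives $\int_{V_i}\|\ext\,\d H^i\|\le2^{d/2}C_de^{\gamma qi}$. The factor $\delta$ cancels in $\d H^i$, so $\|\ext\,\d T_\w^{iq}\|\circ\xi_0\le C\|\ext\,\d H^i\|$ on $V_i$. This proves the lemma for $n=iq$. Fewer than $q$ further steps multiply the integrand by at most $e^{q\Theta}$.
\end{proof}

\begin{lemma}\label{lem:count}
Let $\mu\in\mathcal I$ and $\gamma,\delta>0$. There are an open neighbourhood $\mathcal U'$ of $\mu$ in $\mathcal M_1(M)$ and $C>0$ such that, for small $\e$, every sequence $\w$ in $[-\e,\e]^m$ and every $n$, the set of initial points with $\emp_n\in\mathcal U'$ is covered by at most $Ce^{n(h(\mu)+\gamma)}$ balls $B_\w(\cdot,n,\delta)$.
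\end{lemma}

\begin{proof}
Put $h'=h(\mu)+\gamma$. Take a finite partition $\mathcal A$ of $M$ into sets of diameter at most $\delta$ with $\mu$-null boundaries. For a word $w\in\mathcal A^q$ let $[w]=\bigcap_{j<q}T^{-j}w_j$. Choose $q$ with $-\sum_w\mu[w]\log\mu[w]<qh'$. Then choose a strictly positive probability vector $(p_w)$ with $-\sum_w\mu[w]\log p_w<qh'$. The function
\[
v_\beta(x)=\max\{-\log p_w;\ \dist(T^jx,w_j)\le\beta\text{ for }0\le j<q\}
\]
is non-negative, bounded and upper semicontinuous. As $\beta\to0$ it tends to $-\log p_w$ at $\mu$-almost every point of $[w]$. So for some $\beta>0$ the open set $\mathcal U'=\{\nu;\ \int v_\beta\,\d\nu<qh'\}$ contains $\mu$. Let $\e$ be so small that $\dist(T^j_\w x,T^jx)\le\beta$ for all $x$, $\w$ and $j<q$.

Suppose that $\emp_n\in\mathcal U'$, and let $a_0\dots a_n$ be the itinerary of $X_0,\dots,X_n$ in $\mathcal A$. Then
\[
\sum_{j=0}^{n-q}-\log p_{a_j\dots a_{j+q-1}}\le\sum_{j=0}^{n-1}v_\beta(X_j)<nqh'.
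\]
Hence, for some residue class modulo $q$, the product of $p_{a_j\dots a_{j+q-1}}$ over the indices $j\le n-q$ in that class is at least $e^{-nh'}$. These words are disjoint and cover all but at most $2q$ letters of the itinerary. The products sum to $1$ over all choices of the words, so at most $q(\#\mathcal A)^{2q}e^{nh'}$ itineraries occur. Points with the same itinerary lie in one dynamical ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}\,(1)]
Apply Lemma~\ref{lem:volume} and then Lemma~\ref{lem:count}, both with $\gamma/2$, and integrate over $\w$. This gives
\[
\int_M\E_y\big[J_n\1_{\{\emp_n\in\mathcal U'\}}\big]\rho(\d y)\le Ce^{n(h(\mu)+\gamma)}.
\]
Let $\mathcal U$ be a neighbourhood of $\mu$ whose closure lies in $\mathcal U'$. For large $n$, if $\emp_{n+1}\in\mathcal U$ then the empirical measure of $X_1,\dots,X_n$ lies in $\mathcal U'$. The first step contributes a factor of at most $e^\Theta$ to $J_{n+1}$. By the Markov property and Lemma~\ref{lem:coord}\,(3), $\E_x[J_{n+1}\1_{\{\emp_{n+1}\in\mathcal U\}}]$ is at most $e^\Theta C_\e$ times the integral above.
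\end{proof}

\subsection{Following a deterministic orbit}\label{sec:follow}

Fix $x\in M$ and use the coordinates of Section~\ref{sec:cons}. Fix an integer $q\geq1$ and a multiple $L$ of $q$. In this subsection and the next, ``small $\e$'' means smaller than a threshold that depends on $L$ but not on $x$.

For $b\ge1$, the $b$-th \emph{block} is $\zeta_b=(z_{(b-1)L+1},\dots,z_{bL})$. Put
\[
N_b=\prod_{i=(b-1)L/q}^{bL/q-1}|\ext\,\d T^q(x_{iq})|,\qquad\text{so that}\qquad 1\le|\ext\,\d T^L(x_{(b-1)L})|\le N_b\le C_0^L .
\]
With $l=(b-1)L$, define a measure of mass at most $1$ on the $b$-th block by
\[
\tilde\pi_b(\d\zeta_b)=\1_{\{|y_{l+L}|\le a\e\}}\;\upsilon(\d z_{l+1})\prod_{j=l+1}^{l+L-1}\kappa_j(y_j,\d z_{j+1}).
\]
In words, the first entry has law $\upsilon$, the chain then runs freely, and we keep the paths that end within $a\e$ of the orbit. Since the maps $\Phi_j$ are uniformly Lipschitz, there is $C_L\ge1$ such that all these paths lie in
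\[
\mathcal Z=\{\zeta\in(\R^m)^L;\ \text{every entry has norm at most }C_L\e\}.
\]
We take $\e$ so small that $C_L\e\le r_0$.

\begin{lemma}\label{lem:return}
There is $c_q>0$, independent of $x$, $b$ and $L$, such that for small $\e$ the mass of $\tilde\pi_b$ is at least $c_qL^{-d/2}N_b^{-1}$.
\end{lemma}

\begin{proof}
We may take $b=1$. Let $z_1$ have law $\upsilon$, and let the chain be driven by $\w_1,\dots,\w_{L-1}$. Write $A_{j,l}=A_{l-1}\cdots A_j$, with $A_{l,l}=I$. By Taylor's formula, $y_L=\e V+O_L(\e^2)$, where
\[
V=A_{1,L}\frac{y_1}{\e}+\sum_{j=2}^{L}A_{j,L}R_{j-1}\frac{\w_{j-1}}{\e}.
\]
For small $\e$ it is therefore enough to bound $\P[|V|\le a/2]$ from below.

\step{1}{There is a deterministic ellipsoid $\mathcal E$ of volume at most $C_q'L^{d/2}N_1$ that always contains $V+\frac a2\B$.}
Put $k=L/q$. Grouping the terms with $(i-1)q<j\le iq$, we can write every point of $V+\frac a2\B$ as $\sum_{i=1}^kA_{iq,L}v_i$ with $|v_i|\le C_q$. Such a point lies in $\mathcal E=C_q\sqrt k\,\Gamma_k^{1/2}\B$, where
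\[
\Gamma_l=\sum_{i=1}^lA_{iq,lq}A_{iq,lq}^* .
\]
We have $\Gamma_1=I$ and $\Gamma_{l+1}=I+A\Gamma_lA^*$ with $A=\d T^q(x_{lq})$. Since $\Gamma_l\ge I$, also $\|\ext\Gamma_l^{1/2}\|^2=\det\Gamma_l$. Therefore
\[
\det\Gamma_{l+1}=|\ext(A\Gamma_l^{1/2})|^2\le|\ext A|^2\det\Gamma_l .
\]
By induction $\det\Gamma_k\le N_1^2$, which gives the bound on the volume.

\step{2}{The function $\vartheta(v)=\P[|V-v|\le a/2]$ is largest at $v=0$.}
This is a form of Anderson's inequality~\cite{And}. The vector $V$ is a linear image of $(z_1,\w_1,\dots,\w_{L-1})$, which is uniformly distributed on a symmetric convex body. So $\vartheta$ is a multiple of a marginal of the indicator of a symmetric convex set. It is even, and it is log-concave by Pr\'ekopa's theorem~\cite{Pre}. Hence $\vartheta(0)\ge\sqrt{\vartheta(v)\vartheta(-v)}=\vartheta(v)$.

\medskip
By Step 1, $\vartheta$ vanishes outside $\mathcal E$. Thus $\vol(\frac a2\B)=\int\vartheta\le\vartheta(0)\vol(\mathcal E)$, and the lemma follows.
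\end{proof}

Let $\pi_b$ be the normalisation of $\tilde\pi_b$, regarded as a probability on $\mathcal Z$. For the initial point, fix $0<r\le a\e$, and let $\zeta_0=y_0$ have the uniform law $\pi_0$ on $r\B$. Lemma~\ref{lem:coord}\,(1), applied at every step of a block, gives
\begin{equation}\label{eq:inner}
\pi_b\ge\tilde\pi_b\ge c_0^L\,\upsilon^{\otimes L}\qquad(b\ge1).
\end{equation}
If we apply it only at the first step of each block, and then use Lemma~\ref{lem:return}, we obtain
\begin{equation}\label{eq:outer}
\mathrm{Law}(\zeta_0,\dots,\zeta_\ell)\ \ge\ \pi_0\otimes\bigotimes_{b=1}^\ell(c_0\tilde\pi_b)\ \ge\ \frac{(c_0c_qL^{-d/2})^\ell}{N_1\cdots N_\ell}\;\pi_0\otimes\dots\otimes\pi_\ell .
\end{equation}

\subsection{Keeping the expansion of the orbit}

We now study the derivative under the product measure in~\eqref{eq:outer}, using Appendix~\ref{sec:app} with $D=4^d$. Recall from there that a matrix-valued function $V$ on a probability space with a marked point $o$ is \emph{$(c,p)$-robust} if
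\[
\|f(V)\|_{L^2}\ge\big(c\,|f(V(o))|\big)^p
\]
for every linear functional $f$ of norm at most $1$. Here the marked point is the origin, which corresponds to the unperturbed orbit. Set
\[
B_b(\zeta_{b-1},\zeta_b)=\frac1{2N_b}\,M_{bL-1}(z_{bL-1},z_{bL})\cdots M_{(b-1)L}(z_{(b-1)L},z_{(b-1)L+1}).
\]
This matrix is defined for all values of its arguments, whether or not they come from a trajectory. It is within $O_L(\e)$ of $B_b(0,0)$, and $|B_b(0,0)|\le1/2$. So $|B_b|\le1$ for small $\e$. Put
\[
p_0=1+m/2,\qquad p_1=p_0^2+1,\qquad p=p_1^2 .
\]
The point of the next lemma is that its constants do not depend on $L$.

\begin{lemma}\label{lem:block}
Let $\e$ be small, $\ell\ge1$ and $0\le b\le\ell$. Let $V=B_{b+1}B_b$, where the factors $B_0$ and $B_{\ell+1}$ are omitted. For any fixed values of the other blocks, $\zeta_b\mapsto V$ is $(1/2,p_1)$-robust with respect to $\pi_b$.
\end{lemma}

\begin{proof}
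Let $f$ be a functional of norm at most $1$, and let $t\le 1$ be the value of $|f(V)|$ at $\zeta_b=0$.

\step{1}{There is $c_L'>0$, independent of $\e$, $r$, $x$, $b$, $\ell$, $f$ and the other blocks, such that $\|f(V)\|_{L^2(\pi_b)}\ge c_L'\,t^{p_0^2}$.}
Write $V=\alpha V'$, where $V'$ is a product of at most $2L$ consecutive matrices $M_j/C_0$. Since $1\le N_b\le C_0^L$, the scalar $\alpha$ lies between two positive constants depending only on $L$.

Give the entries of $\zeta_b$ independent laws $\upsilon$, or give $\zeta_0$ the law $\pi_0$ if $b=0$. Regard each of the remaining, fixed, variables $z_j$ as ranging over a one-point probability space. The product of the one or two factors $M_j/C_0$ that contain a given variable has norm at most $1$ and is $2$-Lipschitz in that variable. The variable ranges over a single point, or over a ball of radius at most $a\e\le1/2$ and dimension at most $m$. By Lemma~\ref{lem:lip}, this product is $(1/2,p_0)$-robust.

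Proposition~\ref{prop:chain} now shows that $V'$ is $((2D)^{-2L-1},p_0^2)$-robust for these laws. For $b\ge1$, by~\eqref{eq:inner}, the norm in $L^2(\pi_b)$ is at least $c_0^{L/2}$ times the norm in $L^2(\upsilon^{\otimes L})$. This proves Step 1.

\step{2}{The constant $c_L'$ can be removed at the cost of one power of $t$.}
If $t\le c_L'$, Step 1 gives $\|f(V)\|_{L^2(\pi_b)}\ge t^{p_1}$. Suppose that $t>c_L'$. The oscillation of $V$ is $O_L(\e)$, which is less than $c_L'/2$ for small $\e$. Then $|f(V)|\ge t/2\ge(t/2)^{p_1}$ for every value of $\zeta_b$.
\end{proof}

The following estimate is the core of the lower bound. It holds along every orbit.

\begin{proposition}\label{prop:shadow}
Let $\e$ be small, let $x\in M$ and $n=\ell L$ with $\ell\geq1$, and put
\[
\mathcal N=\prod_{i=0}^{n/q-1}|\ext\,\d T^q(x_{iq})|,\qquad t=(8D^2)^{-\ell}\,\frac{|\ext\,\d T^n(x)|}{\mathcal N}.
\]
If $X_0=\exp_xy_0$ with $y_0$ uniform on $r\B$, where $0<r\le a\e$, then
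\[
\P\Big[\max_{0\le j\le n}\dist(X_j,x_j)\le C_L\e\ \text{ and }\ J_n\ge\frac{\mathcal N\,t^p}{2C_0}\Big]\ \ge\ \frac34\,t^{2p}\,\frac{(c_0c_qL^{-d/2})^\ell}{\mathcal N}.
\]
\end{proposition}

\begin{proof}
Note that $\mathcal N=N_1\cdots N_\ell$. Let $\pi=\pi_0\otimes\dots\otimes\pi_\ell$ and $\mathbf B=B_\ell\cdots B_1$. By Lemma~\ref{lem:block} and Proposition~\ref{prop:chain}, $\mathbf B$ is $((2D)^{-\ell-1},p)$-robust with respect to $\pi$. Its value at the origin has norm $2^{-\ell}|\ext\,\d T^n(x)|/\mathcal N$. Choose a unit functional attaining this norm. Since $(2D)^{-\ell-1}2^{-\ell}\ge(8D^2)^{-\ell}$, we get $\int|\mathbf B|^2\,\d\pi\ge t^{2p}$. As $|\mathbf B|\le1$, it follows that
\[
\pi\big(|\mathbf B|\ge t^p/2\big)\ge\tfrac34\,t^{2p}.
\]
A trajectory whose blocks lie in this set stays within $C_L\e$ of the orbit. It satisfies $J_n\ge\mathcal Nt^p/(2C_0)$ by Lemma~\ref{lem:coord}\,(2). The result follows from~\eqref{eq:outer}.
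\end{proof}

\subsection{Proof of the lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:local}\,(2)]
Write $h=h(\mu)$ and $\chi=\chi(\mu)$. Fix $\beta>0$ with $(8p+4)\beta<\gamma$. This can be done before choosing $q$ and $L$, because $p$ depends only on $m$.

\step{1}{Choice of the constants.}
Choose $q_0$ with $\int\varphi_{q_0}\,\d\mu<\chi+\beta$. After shrinking $\mathcal U$, we may assume that it is an open ball of radius $2\alpha$ about $\mu$, and that $\int\varphi_{q_0}\,\d\nu<\chi+\beta$ for all $\nu\in\mathcal U$. Choose $q$ with $\frac d2\log2+2q_0\Theta\le\beta q$. Applying~\eqref{eq:slide}, with blocks of length $q_0$, to each factor of $\mathcal N$ gives
\begin{equation}\label{eq:N}
\log\mathcal N\le\sum_{j=0}^{n-1}\varphi_{q_0}(x_j)+\beta n .
\end{equation}
Next choose a multiple $L$ of $q$ such that $c_0c_qL^{-d/2}\ge e^{-\beta L}$ and $8D^2\le e^{\beta L}$.

The function $h_\delta(x)=\liminf_n-\frac1n\log\mu(B_0(x,n,\delta))$ satisfies $h_\delta\ge h_\delta\circ T$, so it is almost everywhere constant. By the Brin--Katok formula~\cite{BK}, this constant tends to $h$ as $\delta\to0$. Fix $\delta$ for which it exceeds $h-\beta$.

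Finally, choose $\e_0$ such that for $\e\le\e_0$ Proposition~\ref{prop:shadow} applies, $\Delta_{q_0}(\e)<\beta$, and
\[
C_L\e<\min\{\alpha,\ \delta/2,\ \dist(\supp\mu,\partial)\}.
\]
The last distance is positive by Hypothesis H1. Fix $\e\le\e_0$.

\step{2}{The contribution of one typical orbit.}
Let $x_*$ be the centre of $B$, and choose $0<r\le a\e$ with $B(x_*,2r)\subset B$. The ball $B(x_*,r)$ has positive $\mu$-measure. By the theorems of Birkhoff and Kingman and the choice of $\delta$, there are $n_0$ and a set $G\subset B(x_*,r)\cap\supp\mu$ of positive measure such that, for $x\in G$ and $n\ge n_0$,
\[
\dist\Big(\frac1n\sum_{j<n}\delta_{x_j},\mu\Big)<\alpha,\qquad|\ext\,\d T^n(x)|\ge e^{n(\chi-\beta)},\qquad\mu(B_0(x,n,\delta))\le e^{-n(h-\beta)}.
\]
Let $x\in G$ and let $n=\ell L$ be large. By~\eqref{eq:N},
\[
e^{n(\chi-\beta)}\le|\ext\,\d T^n(x)|\le\mathcal N\le e^{n(\chi+2\beta)},\qquad\text{and hence}\qquad t\ge e^{-4\beta n}.
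\]
Let $\mathcal S_x$ be the set of pairs $(X_0,\w)$ with $X_0\in B(x,r)$ for which the event in Proposition~\ref{prop:shadow} occurs. For some $c(r)>0$,
\[
(\rho\otimes\P)(\mathcal S_x)\ge c(r)\,e^{-n(\chi+(8p+3)\beta)}.
\]

Let $n-L<n'\le n$. On $\mathcal S_x$ we have $X_0\in B$, $\tau>n'$ and $\emp_{n'}\in\mathcal U$, by the bound on $C_L\e$. Moreover $J_{n'}\ge e^{-L\Theta}J_n$. Together with~\eqref{eq:chi}, this gives, for large $n$,
\[
\chi-(4p+2)\beta\le\chi_{n'}\le\chi+3\beta .
\]
So $\mathcal S_x$ is contained in the event of the theorem at time $n'$.

\step{3}{Summation over orbits.}
Choose a maximal subset $G_n$ of $G$ in which no point lies in the ball $B_0(\cdot,n,\delta)$ of another. These balls cover $G$, so $\#G_n\ge\mu(G)e^{n(h-\beta)}$. Since $2C_L\e<\delta$, the sets $\mathcal S_x$ with $x\in G_n$ are pairwise disjoint. Their union has measure at least
\[
c(r)\mu(G)\,e^{n(h-\chi-(8p+4)\beta)}.
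\]
Every large integer occurs as some $n'$, so the proof is complete.
\end{proof}

\section{The global problem}\label{sec:global}

\subsection{Proof of the main (global) result}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Since $\chi$ is affine and upper semicontinuous, $\mathcal D$ is compact and convex. The function $G_s$ is affine on $\mathcal D$ and upper semicontinuous on $\mathcal X$. Taking $\sigma=\chi(\mu)$ shows that $\max G_s\ge P_s$. So $\mathcal D_s$ is non-empty, compact and convex.

For $\mathcal C\subset\mathcal X$, let $Z_n(\mathcal C)$ be the contribution to $Z_n$ of the event $\{(\emp_n,\chi_n)\in\mathcal C\}$.

\step{1}{For every closed set $\mathcal C\subset\mathcal X$,}
\begin{equation}\label{eq:closed}
\limsup_{\e\to0}\limsup_{n\to\infty}\frac1n\log Z_n(\mathcal C)\le\sup_{\mathcal C}G_s .
\end{equation}
Write the weight as
\[
e^{S_n\psi}J_n^s=\exp\Big(n\int\psi\,\d\emp_n+n(s-1)\chi_n\Big)\,J_n ,
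\]
and let $\gamma>0$. By Theorem~\ref{thm:local}\,(1) and continuity, every $(\mu,\sigma)\in\mathcal C\cap\mathcal D$ has an open neighbourhood $\mathcal V$ with $\limsup_n\frac1n\log Z_n(\mathcal V)\le G_s(\mu,\sigma)+2\gamma$ for small $\e$. Finitely many such sets $\mathcal V_i$ cover $\mathcal C\cap\mathcal D$. Together with $\mathcal X\setminus\mathcal C$, they cover a neighbourhood of $\mathcal D$. By Lemma~\ref{lem:D}, $Z_n(\mathcal C)\le\sum_iZ_n(\mathcal V_i)$ for small $\e$ and large $n$. This proves~\eqref{eq:closed}.

\step{2}{The first inequality in item (1) holds.}
Let $\mu\in\mathcal I$ be ergodic and let $\gamma>0$. Apply Theorem~\ref{thm:local}\,(2) with $\mathcal U=\{\nu;\ \int\psi\,\d\nu>\int\psi\,\d\mu-\gamma\}$. On the event considered there, the weight is at least $\exp n(\int\psi\,\d\mu+s\chi(\mu)-(1+s)\gamma)$. Hence, for small $\e$ and every ball $B$ centred in $\supp\mu$,
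\begin{equation}\label{eq:ball}
\liminf_{n\to\infty}\frac1n\log\int_B\E_y\big[e^{S_n\psi}J_n^s\1_{\{\tau>n\}}\big]\rho(\d y)\ge G_s(\mu,\chi(\mu))-(2+s)\gamma .
\end{equation}
If $\eta$ is the normalised volume, take $B\subset K$, let $\e\to0$ and then $\gamma\to0$, and take the supremum over $\mu$.

If $\eta=\delta_x$, let $\mu$ be an ergodic measure attaining $P_s$ with $x\in\supp\mu$. For small $\e$, the inverse of $\d T_{\w_0}(x)$ is bounded. So omitting the first step changes the weight by a bounded factor. By Lemma~\ref{lem:coord}\,(3), the density of $X_1$ is bounded below on a ball $B$ about $T(x)\in\supp\mu$. The Markov property and~\eqref{eq:ball} give the claim.

\step{3}{Conclusion.}
Item (1) follows from Step 2 and from Step 1 with $\mathcal C=\mathcal X$.

For item (2), let $\mathcal C=\mathcal X\setminus\mathcal O$. This set is compact and disjoint from $\mathcal D_s$, so upper semicontinuity gives $c>0$ with $\sup_{\mathcal C}G_s<P_s-3c$. By Steps 1 and 2, $Z_n(\mathcal C)/Z_n\le e^{-cn}$ for small $\e$ and large $n$.

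For item (3), apply item (2) to the open $\beta$-neighbourhood of $\mathcal D_s$, for any $\beta>0$. Its closure is convex and has $\Q_n$-probability tending to $1$. It therefore contains $(\nu_\e,\sigma_\e)$ for all small $\e$.

For item (4), let $s\ge1$ and $(\mu,\sigma)\in\mathcal D$. Then $G_s(\mu,\sigma)\le G_s(\mu,\chi(\mu))\le P_s$. On $\mathcal D_s$ both inequalities are equalities, and for $s>1$ the first equality forces $\sigma=\chi(\mu)$.
\end{proof}

\subsection{Proofs of the results in the Introduction}

\begin{proof}[Proof of Theorems A and B]
The limit $\lambda_\e$ exists by Remark~\ref{rmk:limit}. By compactness, every quasi-ergodic measure is the first component of a pair $(\nu_\e,\sigma_\e)$ as in Theorem~\ref{thm:global}\,(3). So items (1), (3) and (4) of that theorem give Theorem~B\,(1). The case $s=1$ is Theorem~A. Theorem~B\,(2) follows from item (1) and the example in Section~\ref{ex:eight}.
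\end{proof}

\begin{proof}[Proof of Corollary A1]
If the entropy map is upper semicontinuous, then every ergodic measure is the unique equilibrium state of some continuous potential~\cite{Phe,Jen}. A transitive $\mathcal C^\infty$ surface diffeomorphism with positive entropy has a unique measure of maximal entropy~\cite{BCS}. In both cases Theorem~A applies.
\end{proof}

\begin{proof}[Proof of Corollary B1]
Let $\Lambda_0=\bigcap_{n\in\mathbb Z}T^n(K)$. Domination means that the splitting is continuous and invariant, and that $\|\d T^N|_{E^{cs}}\|\,\|(\d T^N|_{E^{cu}})^{-1}\|\le1/2$ on $\Lambda_0$ for some $N$.

\step{1}{Let $\beta>0$. For small $\e$ and large $n$, we have $\chi_n\ge\int u\,\d\emp_n-2\beta$ on $\{\tau>n\}$.}
Extend the splitting continuously to a neighbourhood of $\Lambda_0$, and consider the cones of width $\alpha$ about $E^{cu}$. On $\Lambda_0$, the map $\d T^N$ sends them into the cones of width $\alpha/2$. Choose $\alpha$ small, and then an open neighbourhood $V$ of $\Lambda_0$ and $\e$ small. By continuity, along any $N$ random steps in $V$, the derivative preserves the cones of width $\alpha$. It also multiplies the volume of every plane of dimension $\dim E^{cu}$ in the cone by at least $e^{S_Nu-\beta N}$.

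By compactness there is $n_1$ such that, for small $\e$, a trajectory with $\tau>n$ satisfies $X_j\in V$ for $n_1\le j\le n-n_1$. The maps $\d T_{\w_j}$ have bounded inverses, so the boundedly many remaining steps change $J_n$ by a bounded factor. Thus $J_n\ge C^{-1}e^{S_nu-\beta n}$, which proves Step 1.

\step{2}{Conclusion.}
Apply Theorem~\ref{thm:global} with $s=0$ and potential $\psi+u$, and write $P=P(T,\psi,\Lambda)$. Every $\mu\in\mathcal I$ satisfies $\int u\,\d\mu\le\chi(\mu)$, with equality for $\nu$ by the sign condition. Hence $P_0=P$.

On the closed set $\mathcal C_\beta=\{(\mu,\sigma);\ \sigma\ge\int u\,\d\mu-2\beta\}$ we have $G_0\le P+2\beta$. By Step 1, $Z_n=Z_n(\mathcal C_\beta)$ for small $\e$ and large $n$. So~\eqref{eq:closed} and item (1) give $\log\lambda_\e\to P$.

Finally, let $(\mu,\sigma)$ be an accumulation point of $(\nu_\e,\sigma_\e)$ as $\e\to0$. It lies in $\mathcal D_0$ by item (3), and $\sigma\ge\int u\,\d\mu$ by Step 1. Therefore $h(\mu)+\int\psi\,\d\mu\ge G_0(\mu,\sigma)\ge P$, and so $\mu=\nu$.
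\end{proof}

\appendix

\section{An anti-concentration inequality for products of random matrices}\label{sec:app}

We compare the size of a random matrix product with its value at one marked point, which typically has probability zero. No invertibility is assumed, and the matrices may depend on the randomness in a degenerate way.

Let $\mathbb M$ be the space of real square matrices of a fixed size, with the Hilbert--Schmidt inner product, and let $D=\dim\mathbb M$. A \emph{pointed probability space} is a probability space $(\mathcal Z,\pi)$ with a marked point $o\in\mathcal Z$. A product of such spaces carries the product measure and is marked at $(o,\dots,o)$. All functions are bounded, measurable and defined at every point.

\begin{definition}
Let $0<c\le1\le p$. A function $V:\mathcal Z\to\mathbb M$ is \emph{$(c,p)$-robust} if
\[
\|f(V)\|_{L^2(\pi)}\ge\big(c\,|f(V(o))|\big)^p
\]
for every linear functional $f$ on $\mathbb M$ of norm at most $1$.
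\end{definition}

\begin{lemma}\label{lem:lip}
Let $\mathcal Z$ be a single point, or a Euclidean ball of dimension at most $m$ and radius $r$, with the uniform measure and marked at its centre. Assume that $|V|\le1$ and, in the second case, that $V$ is $r^{-1}$-Lipschitz. Then $V$ is $(1/2,1+m/2)$-robust.
\end{lemma}

\begin{proof}
Let $t=|f(V(o))|\le1$. For a single point the claim is $t\ge(t/2)^{1+m/2}$. For a ball, $|f(V)|\ge t/2$ on the concentric ball of radius $rt/2$, which has probability at least $(t/2)^m$.
\end{proof}

The key observation is that multiplying independent factors does not change the exponent $p$.

\begin{lemma}\label{lem:tensor}
If $V_j:\mathcal Z_j\to\mathbb M$ is $(c,p)$-robust for $1\le j\le k$, then $V_k(z_k)\cdots V_1(z_1)$ is $((c/D)^k,p)$-robust on $\mathcal Z_1\times\dots\times\mathcal Z_k$.
\end{lemma}

\begin{proof}
For each $j$, choose an orthonormal basis $(E_{j,i})_{1\le i\le D}$ of $\mathbb M$ that diagonalises the quadratic form $E\mapsto\int\langle V_j,E\rangle^2\,\d\pi_j$. The coordinates $v_{j,i}=\langle V_j,E_{j,i}\rangle$ are then pairwise orthogonal in $L^2(\pi_j)$. Let $t_{j,i}$ be their norms. Robustness gives $|v_{j,i}(o)|\le c^{-1}t_{j,i}^{1/p}$.

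Let $f$ have norm at most $1$ and put $g=f(V_k\cdots V_1)$. Then
\[
g=\sum_{I=(i_1,\dots,i_k)}g_I\prod_{j=1}^kv_{j,i_j},\qquad g_I=f(E_{k,i_k}\cdots E_{1,i_1}),
\]
and $|g_I|\le1$ by submultiplicativity. The terms of this sum are orthogonal for the product measure. Hence $|g_I|t_I\le\|g\|_{L^2}$ for every $I$, where $t_I=\prod_jt_{j,i_j}$. Since $|g_I|\le|g_I|^{1/p}$,
\[
|g(o)|\le c^{-k}\sum_I|g_I|\,t_I^{1/p}\le c^{-k}\sum_I\big(|g_I|t_I\big)^{1/p}\le(D/c)^k\,\|g\|_{L^2}^{1/p}.\qedhere
\]
\end{proof}

In our application, consecutive factors share a variable. This changes the exponent only once, whatever the number of factors.

\begin{proposition}\label{prop:chain}
Let $\ell\geq1$ and let $\mathcal Z_0,\dots,\mathcal Z_\ell$ be pointed probability spaces. For $1\le j\le\ell$, let $B_j:\mathcal Z_{j-1}\times\mathcal Z_j\to\mathbb M$ satisfy $|B_j|\le1$. Put $V_0=B_1$, $V_\ell=B_\ell$, and $V_j=B_{j+1}B_j$ for $0<j<\ell$. Assume that $z_j\mapsto V_j$ is $(c,p)$-robust for each $j$ and all values of the other variables. Then $B_\ell\cdots B_1$ is $((c/D)^{\ell+1},p^2)$-robust on $\mathcal Z_0\times\dots\times\mathcal Z_\ell$.
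\end{proposition}

\begin{proof}
Each $B_j$ contains exactly one variable of even index and one of odd index. So $B_\ell\cdots B_1$ is the ordered product of the $V_j$ with $j$ even, and also the ordered product of the $V_j$ with $j$ odd. Let $k_0$ and $k_1$ be the numbers of even and odd indices, so that $k_0+k_1=\ell+1$.

Let $f$ have norm at most $1$ and put $g=f(B_\ell\cdots B_1)$. Let $g'$ be the function of the odd variables obtained from $g$ by setting every even variable to $o$. For fixed odd variables, Lemma~\ref{lem:tensor} applied to the even ones gives
\[
\int g^2\,\d\pi_{\mathrm{even}}\ge\big((c/D)^{k_0}|g'|\big)^{2p}.
\]
Integrate over the odd variables and use Jensen's inequality. This yields $\|g\|_{L^2}\ge\big((c/D)^{k_0}\|g'\|_{L^2}\big)^p$. A second application of Lemma~\ref{lem:tensor} gives $\|g'\|_{L^2}\ge\big((c/D)^{k_1}|g(o)|\big)^p$. Since $c/D\le1\le p$, we conclude that
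\[
\|g\|_{L^2}\ge\big((c/D)^{\ell+1}|g(o)|\big)^{p^2}.\qedhere
\]
\end{proof}

\end{document}
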